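\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\LC}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{On Minimax Rates and the Plug-in Principle for Integrated Functionals of Monotone and Log-concave Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

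\begin{document}
\maketitle

\begin{abstract}
We find the minimax exponent for estimating $\int h(f)$, for every smooth $h$ and in every dimension $d$, when the bounded density $f$ is only known to be coordinatewise nonincreasing, or only known to be log-concave. The answer is governed by the algebraic degree of $h$. If $h$ is a polynomial of degree $k\ge2$, the rate is the slower of $n^{-1/2}$ and $n^{-(dk+1)/(d(dk-d+2))}$ for monotone densities. For log-concave densities it is the slower of $n^{-1/2}$ and $n^{-2(k+1)/(k(d+1)+2)}$, up to a factor $n^{o(1)}$. For every other smooth $h$ these exponents are replaced by their limits $1/d$ and $2/(d+1)$, and a first order estimator attains them. In particular, no smooth nonlinear integrated functional of a monotone density admits a uniformly $\sqrt n$-consistent estimator when $d\ge3$. We also show that the entropy of a log-concave density admits no such estimator when $d\ge4$, and that the tuning parameter-free maximum likelihood plug-in is then minimax optimal up to logarithmic factors.
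\end{abstract}

\noindent\textbf{Keywords:} entropy, higher order $U$-statistic, minimax lower bound, nonparametric maximum likelihood estimator, quadratic functional, shape constraints.

\section{Introduction}

The accuracy with which an integrated functional of a density can be estimated is well understood under smoothness assumptions. Over a H\"older ball of order $s$ in $d$ dimensions, the quadratic and the cubic functionals have the common minimax rate $n^{-1/2}+n^{-4s/(4s+d)}$, and a Taylor expansion carries this rate over to other smooth functionals; see \citet{BR88}, \citet{BM95}, \citet{KP96} and \citet{TLRV08}. The optimal procedures correct a plug-in estimator by carefully tuned $U$-statistics.

Shape restrictions offer a way around tuning, since the nonparametric maximum likelihood estimator (NPMLE) exists without regularization. \citet{MS18} proved that, for a nonincreasing density on the half line, the plug-in estimator of $\int h(f)$ based on the NPMLE is $\sqrt n$-consistent and efficient. They pointed out that this agrees with a count of derivatives, a monotone function having one, and they proposed studying other shape restrictions such as log-concavity.

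This leads to two basic questions. How well can any procedure estimate a functional under a shape restriction alone? And when do higher order corrections improve on the plug-in principle? Counting one derivative for monotonicity and two for log-concavity would predict the parametric rate for $d\le4$ and $d\le8$ respectively, for all smooth functionals. We determine the minimax exponents for both classes in all dimensions, and find that both predictions fail.

\subsection{Problem formulation and summary of the results}

Let $X_1,\dots,X_n$ be i.i.d.\ with density $f$ on $\R^d$, and fix $B>1$. We consider
\begin{align*}
\M_d&:=\{\text{densities $f\le B$ on $[0,1]^d$ that are nonincreasing in each coordinate}\},\\
\LC_d&:=\{\text{log-concave densities $f\le B$ on $\R^d$}\}.
\end{align*}
No smoothness or positivity is assumed, and members of $\LC_d$ may have any convex support. For a known function $h$, the target and its minimax risk over a class $\F$ are
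\[
\mu(h,f):=\int h(f(x))\,dx,\qquad R_n(h,\F):=\inf_{T_n}\sup_{f\in\F}\E|T_n-\mu(h,f)|.
\]
Let $k$ be the degree of $h$, with $k=\infty$ if $h$ is not a polynomial. Put
\begin{equation}\label{eq:exponents}
\alpha(d,k):=\frac{dk+1}{d(dk-d+2)},\qquad \beta(d,k):=\frac{2(k+1)}{k(d+1)+2}.
\end{equation}
As $k\to\infty$ these decrease to $\alpha(d,\infty):=1/d$ and $\beta(d,\infty):=2/(d+1)$. Our main results, Theorems~\ref{thm:mon} and~\ref{thm:lc}, give
\[
R_n(h,\M_d)=n^{-\min\{1/2,\,\alpha(d,k)\}+o(1)},\qquad
R_n(h,\LC_d)=n^{-\min\{1/2,\,\beta(d,k)\}+o(1)}.
\]
For polynomial functionals of a monotone density we obtain the rate up to constants. For example, $\int f^2$ has exponent $(2d+1)/(d(d+2))$ over $\M_d$ when $d\ge3$, and $3/(d+2)$ over $\LC_d$ when $d\ge4$.

It follows that higher order corrections can improve the exponent only for polynomials. For all other smooth $h$, the classical one-step estimator has the optimal exponent (Proposition~\ref{prop:onestep}). For the entropy of a log-concave density, the NPMLE needs no correction at all (Theorem~\ref{thm:entropy}).

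\subsection{Comparison with the literature}

\citet{MS18} treat $d=1$, where the rate is parametric. In higher dimensions, the risk of estimating the function itself is known up to logarithms. It is $n^{-2/(d+1)}$ in squared Hellinger distance for log-concave densities \citep{KS16,KDR19}, and $n^{-1/d}$ in squared error for isotonic regression \citep{HWCS19}. Those lower bounds perturb the function on caps and on an antichain of cubes. The same cells form the coarse scale of our construction. We are not aware of earlier minimax rates for nonlinear integrated functionals over $\M_d$ or $\LC_d$ outside the parametric regime.

The closest results concern the volume of a convex body from which uniform points are drawn. There the rate is $n^{-(d+3)/(2d+2)}$, which is faster than $n^{-1/2}$ for every $d$ \citep{KT93,G97,BR16}. The entropy of a uniform law is the logarithm of its volume. Theorem~\ref{thm:entropy} shows that this gain disappears for general log-concave laws, although uniform laws are already essentially least favorable for density estimation.

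A gap between polynomial and non-polynomial functionals is known for norms over smoothness classes \citep{LNS99,GL22}, and \citet{HJWW20} found the rate for entropy over Lipschitz balls. In those problems the non-polynomial integrand is singular at zero. Here the gap is present for analytic $h$, and each degree has its own exponent.

We borrow several tools. Priors with matching moments come from \citet{LNS99} and \citet{CL11}. Locating a boundary with a preliminary sample is familiar from \citet{KT93} and \citet{G97}. Discarding part of the frequency range of a cubic $U$-statistic is an idea of \citet{KP96}. Local approximation by functions of one variable, at parabolic scales, underlies wedgelets and curvelets \citep{D99,CD04}.

The upper bound over $\LC_d$ rests on an approximation of this last kind for arbitrary log-concave densities (Lemma~\ref{lem:ridge}), and on a kernel of small norm that works for all directions at once (Lemma~\ref{lem:kernel}). The matching lower bounds hide fine perturbations on a surface whose position and direction cannot be learned.

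\subsection{Organization of the paper}

Section~\ref{sec:main} contains notation, assumptions and the minimax rates. Section~\ref{sec:plugin} treats first order estimators and the entropy. Open problems appear in Section~\ref{sec:disc}, and Section~\ref{sec:proofs} contains the proofs.

\section{Minimax Estimation of $\mu(h,f)$}\label{sec:main}

\subsection{Preliminaries}

We write $P$ for the law of $X_1$ and $\P_n$ for the empirical measure. The volume of a set $A$ is $|A|$, the Lebesgue average over it is $\avg_A$, and $\TV$ denotes the total variation of a function. If $S$ is a box or a ball, $aS$ is its dilation about its center. Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, may depend on $d$, $B$, $h$ and a fixed order $k$. Throughout, $n$ is large. An estimator may use a bounded number of independent samples of size $n$, as splitting the data only changes constants.

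Log-concave densities are taken upper semicontinuous, and $\hat f_n$ is the NPMLE over all of them. Let $H(f):=-\int f\log f$. Let $\LC^*$ be the set of log-concave densities whose mean has norm at most $1$ and whose covariance has eigenvalues in $[1/2,2]$. We use the following known facts.
\begin{itemize}
\item[(F1)] Uniformly in log-concave $f$, $\E\int(\hat f_n^{1/2}-f^{1/2})^2\lesssim n^{-4/5}+n^{-2/(d+1)}\log n$. See \citet[Theorem 5]{KS16} for $d\le3$ and \citet[Theorem 1]{KDR19} for $d\ge4$.
\item[(F2)] For $d\ge4$, uniformly in log-concave $f$, $\E\sup_{K\text{ convex}}|\P_n(K)-P(K)|\lesssim n^{-2/(d+1)}$ \citep[Section 2]{KDR19}.
\item[(F3)] Every $f\in\LC^*$ satisfies $f(x)\le Ce^{-c|x|}$, and $f\ge c$ on the ball of radius $c$ about its mean. See \citet[Theorem 5.14]{LV07} and \citet[Theorem 2]{KS16}.
\item[(F4)] Let a convex body $K$ contain a ball of radius $R$. The points of $\partial K$ that belong to no ball of radius $t$ contained in $K$ make up a fraction at most $(d-1)t/R$ of the surface area \citep[Lemma 4]{SW90}.
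\item[(F5)] Every log-concave density satisfies $H(f)\le d-\log\sup f$ \citep{BM11}.
\end{itemize}
We also use a consequence of Hoeffding's variance formula. If $U_n$ is the $U$-statistic with a kernel $K$ of order $k$, not necessarily symmetric, then
\begin{equation}\label{eq:hoeffding}
\Var(U_n)\lesssim\sum_{\emptyset\ne I\subset\{1,\dots,k\}}n^{-|I|}\,\E\big(\E[K(X_1,\dots,X_k)\mid X_i,\ i\in I]\big)^2.
\end{equation}

\subsection{Assumptions}

\begin{itemize}
\item[(A1)] $h\in C^2([0,B])$, $h(0)=0$, and $h$ is not linear on $[0,B]$.
\item[(A2)] $h\in C^\infty((0,B))$.
\end{itemize}
Condition (A1) makes $\mu(h,f)$ finite and excludes constant functionals. It suffices for the upper bounds. Condition (A2) is used only in the lower bounds. The degree $k\in\{2,3,\dots,\infty\}$ refers to $h$ on $[0,B]$.

\subsection{The minimax rates}

\begin{theorem}\label{thm:mon}
Assume (A1)--(A2) and let $d\ge1$. If $k<\infty$, then
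\[
R_n(h,\M_d)\asymp n^{-1/2}+n^{-\alpha(d,k)}.
\]
If $k=\infty$, then $n^{-1/2}+n^{-1/d-o(1)}\lesssim R_n(h,\M_d)\lesssim n^{-1/2}+n^{-1/d}$.
\end{theorem}

\begin{theorem}\label{thm:lc}
Assume (A1)--(A2) and let $d\ge1$. For every $k\in\{2,3,\dots,\infty\}$,
\[
R_n(h,\LC_d)=n^{-\min\{1/2,\,\beta(d,k)\}+o(1)}.
\]
If $k<\infty$, the lower bound holds in the form $R_n(h,\LC_d)\gtrsim n^{-1/2}+n^{-\beta(d,k)}$.
\end{theorem}

The lower bounds are proved in Section~\ref{sec:lower}, and the upper bounds in Sections~\ref{sec:upmon} and~\ref{sec:uplc}. Table~\ref{tab} lists some values.

\begin{table}[ht]
\centering
\begin{tabular}{c ccc ccc}
\toprule
&\multicolumn{3}{c}{monotone}&\multicolumn{3}{c}{log-concave}\\
$d$&$k=2$&$k=3$&$k=\infty$&$k=2$&$k=3$&$k=\infty$\\
\midrule
$1,2$&$1/2$&$1/2$&$1/2$&$1/2$&$1/2$&$1/2$\\
$3$&$7/15$&$5/12$&$1/3$&$1/2$&$1/2$&$1/2$\\
$4$&$3/8$&$13/40$&$1/4$&$1/2$&$8/17$&$2/5$\\
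$5$&$11/35$&$4/15$&$1/5$&$3/7$&$2/5$&$1/3$\\
\bottomrule
\end{tabular}
\caption{Minimax exponents for estimating $\mu(h,f)$.}\label{tab}
\end{table}

\begin{remark}[The parametric range]
Over $\M_d$, a uniformly $\sqrt n$-consistent estimator exists if and only if $d\le2$, whatever $h$ is. Over $\LC_d$, the exponent is $1/2$ if and only if $d\le3$, or $d=4$ and $h$ is quadratic.
\end{remark}

\begin{remark}[Origin of the exponents]
The following quantities are used throughout the proofs:
\begin{equation}\label{eq:scales}
\begin{aligned}
\M_d:&\quad r:=1/\lceil n^{1/d}\rceil,&\quad N&:=r^{1-d},&\quad p&:=2+d(k-1);\\
\LC_d:&\quad r:=n^{-1/(d+1)},&\quad N&:=r^{1-d},&\quad p&:=1+k(d+1)/2.
\end{aligned}
\end{equation}
A density in either class can drop sharply along a hypersurface. The data confine this surface to about $N$ cells of volume $1/n$, but cannot locate it within a cell. If the drop fills a fraction $\eps$ of each cell, its fine structure affects the functional by $N\eps/n$. When this structure is visible only through $k$-tuples of observations, each cell carries an amount $\eps^p$ of information about it. Hence $\eps=N^{-1/p}$, and $N\eps/n$ is the rate given by \eqref{eq:exponents}.
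\end{remark}

\section{Optimality of the Plug-in Principle}\label{sec:plugin}

Let $\tilde f$ be an integrable pilot estimator with values in $[0,B]$, computed from an independent sample. The one-step estimator is
\[
\tilde\mu:=\mu(h,\tilde f)+\P_n[h'\circ\tilde f]-\int\tilde f\,h'(\tilde f).
\]
Given $\tilde f$, its variance is $O(1/n)$, and by Taylor's formula its bias is $O(\|\tilde f-f\|_2^2)$. Thus
\begin{equation}\label{eq:onestep}
\E|\tilde\mu-\mu(h,f)|\lesssim n^{-1/2}+\E\|\tilde f-f\|_2^2.
\end{equation}

\begin{proposition}\label{prop:onestep}
Assume (A1). Over $\LC_d$, the pilot $\tilde f=\hat f_n\wedge B$ gives $\tilde\mu$ a risk $O(n^{-1/2}+n^{-2/(d+1)}\log n)$. Over $\M_d$, there is a pilot that gives a risk $O(n^{-1/2}+n^{-1/d})$.
\end{proposition}

The first statement is immediate from \eqref{eq:onestep} and (F1), since $|\tilde f-f|\le2B^{1/2}|\hat f_n^{1/2}-f^{1/2}|$. The second is proved in Section~\ref{sec:upmon}. By Theorems~\ref{thm:mon} and~\ref{thm:lc}, no estimator has better exponents than these when $h$ is smooth and not a polynomial.

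The entropy does not satisfy (A1). It is affine equivariant, so it can be studied over the class $\overline\LC_d$ of all log-concave densities.

\begin{theorem}\label{thm:entropy}
Let $d\ge4$. Then
\[
\frac{n^{-2/(d+1)}}{(\log n)^{9/2}}\lesssim\inf_{T_n}\sup_{f\in\overline\LC_d}\E\big[1\wedge|T_n-H(f)|\big],
\]
and the plug-in estimator satisfies
\[
\sup_{f\in\overline\LC_d}\E\big[1\wedge|H(\hat f_n)-H(f)|\big]\lesssim n^{-2/(d+1)}\log n.
\]
\end{theorem}

The proof is in Section~\ref{sec:entropy}. The main point is the lower bound, which holds already for densities that are concave on their support. The upper bound is a short consequence of (F2).

\begin{remark}[Monomial functionals]
For $\int f^k$ with $d\ge4$, the plug-in estimator loses a power of $n$. Indeed, let $f$ be uniform on a ball of volume one. As $\hat f_n$ is supported on the convex hull $C_n$ of the data, Jensen's inequality gives $\int\hat f_n^k-\int f^k\ge1-|C_n|$. The right side has expectation of order $n^{-2/(d+1)}$ \citep{A91}, whereas $\beta(d,k)>2/(d+1)$.
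\end{remark}

\section{Discussion}\label{sec:disc}

For both shape restrictions, the worst case difficulty of a functional comes from the sharp edges that the restriction allows. This is why counting derivatives gives the wrong thresholds.

Several questions remain. We have not identified the factors $n^{o(1)}$, or the power of the logarithm for the entropy. In particular, we do not decide whether the risk over $\LC_d$ is exactly of order $n^{-1/2}$ in the borderline cases. Our bounds are uniform, and faster rates may hold at a fixed regular density. Finally, the estimator of Section~\ref{sec:uplc} is a theoretical construction, and a practical version would be of interest.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the lower bounds in Theorems~\ref{thm:mon} and~\ref{thm:lc}}\label{sec:lower}

By Le Cam's two point method, the bound $n^{-1/2}$ holds as soon as the functional has a nonzero derivative along a regular one-parameter submodel.

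For $\M_d$, (A1) provides $0<c_-<1<c_+<B$ with $h'(c_-)\ne h'(c_+)$. Take the density equal to $c_+$ for $x_1$ below a threshold and to $c_-$ above it, and move mass between the two parts.

For $\LC_d$, take $f_t(x)=t\exp(-t\,v_d|x|^d)$ for $0<t<B$, where $v_d$ is the volume of the unit ball. Then $\mu(h,f_t)=t^{-1}\int_0^th(u)u^{-1}du$, which is constant in $t$ only if $h$ is linear.

This settles $d=1$. For $d\ge2$ it suffices to prove the next proposition. If $h$ is not a polynomial, it applies with every $k$.

\begin{proposition}\label{prop:lower}
Let $d,k\ge2$ and suppose that $h^{(k)}(a)\ne0$ for some $a\in(0,B)$. Then, for both classes and with the notation \eqref{eq:scales}, $R_n\gtrsim N^{1-1/p}/n$.
\end{proposition}

We use the method of two fuzzy hypotheses in the following form.

\begin{lemma}\label{lem:fuzzy}
Let $g$ be a random function with values in $[0,B']$, $B'<B$, supported on a deterministic set of volume $O(1)$. Consider two priors for $g$. Under both, $g$ equals one fixed function outside $O(N)$ disjoint cells of volume $O(1/n)$, its restrictions to the cells are independent, $\E\int g=1$, and $g/\int g\in\F$. Suppose that:
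\begin{itemize}
\item[(i)] the two prior means of $\mu(h,g)$ differ by $\Delta$, where $n\Delta/\sqrt N\to\infty$;
\item[(ii)] the two laws of the Poisson process with intensity $2ng$ are within total variation distance $1/2$.
\end{itemize}
If $h(u)$ and $uh'(u)$ are bounded on $(0,B]$, then every estimator satisfies $\sup_{f\in\F}\P(|T_n-\mu(h,f)|\ge\Delta/4)\ge1/5$.
\end{lemma}

\begin{proof}
Both $\int g$ and $\mu(h,g)$ have variance $O(N/n^2)$. Moreover, $f=g/\int g$ satisfies $|\mu(h,f)-\mu(h,g)|\lesssim|\int g-1|$. Hence $\mu(h,f)$ is within $o_\P(\Delta)$ of the prior mean of $\mu(h,g)$. With probability tending to one the process has at least $n$ points, and $n$ of them chosen at random form a sample from $f$. An estimator violating the conclusion would therefore give a test whose two errors sum to at most $2/5+o(1)$. This contradicts (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
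Let $\eps:=c_1N^{-1/p}$, where $c_1$ is small. Implied constants do not depend on $c_1$. Write $x=(y,x_d)$ with $y\in\R^{d-1}$.

\medskip\noindent\textbf{Step 1: a standard cell.} In the monotone case fix $0<c_0<\min(a,B-a)$, and set
\[
\mathcal C:=[0,1]^d,\quad a_0:=a,\quad\sigma:=\eps,\quad\rho(t):=a-c_0\tanh t,\quad t_\theta(x):=\frac{x_1+\dots+x_d-\theta}{\eps},
\]
with $\theta$ uniform on $[1/2,3/4]$. In the log-concave case fix $a_0\in(a,B)$, and set
\begin{gather*}
\mathcal C:=\{|y|^2\le x_d\le1\},\quad\sigma:=\sqrt\eps,\quad\rho(t):=a_0(a/a_0)^{(1-t)_+^2},\\
t_\theta(x):=\frac{x_d-|y|^2/4-\theta_0-\theta_1\cdot y}{\eps},
\end{gather*}
with $\theta=(\theta_0,\theta_1)$ uniform on $[1/4,1/2]\times\{|\theta_1|\le1/8\}$. In both cases $\rho(0)=a$.

We choose a smooth $\psi$ supported in $[-1/2,1/2]$ that is orthogonal to all polynomials of degree less than $d$ and satisfies $\int h^{(k)}(\rho(t))\psi(t)^kdt\ne0$. To find one, take a narrow spike of mass one, and cancel its first $d$ moments by a smooth correction. The correction stays bounded as the spike narrows, so eventually $\int\psi^k>0$. Then contract the support towards $0$.

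Let $\chi\ge0$ be a nonzero smooth function supported in the open unit ball of $\R^{d-1}$. Take $J\asymp\sigma^{1-d}$ disjoint balls of radius $\sigma$ in $[0,1/(4d)]^{d-1}$, with centers $y_j$. Define
\[
b_{\theta,j}(x):=\chi\Big(\frac{y-y_j}{\sigma}\Big)\psi(t_\theta(x)),\qquad g_{\theta,w}:=\rho\circ t_\theta+\sum_{j=1}^Jw_jb_{\theta,j},\qquad w\in[0,c_2]^J.
\]
Each bump is supported in $\mathcal C$, on a set of volume $O(v)$, where $v:=\sigma^{d-1}\eps$. Note that $Jv\asymp\eps$.

If $c_2$ is a small constant, $g_{\theta,w}$ has the required shape. In the monotone case, its partial derivatives on the bumps are $\eps^{-1}(\rho'(t_\theta)+O(c_2))<0$, and its values lie in $[a-c_0,a+c_0]$.

In the log-concave case, $\log\rho$ is concave and nondecreasing and $t_\theta$ is concave, so $\log\rho\circ t_\theta$ is concave. On the bumps, its Hessian is the quadratic form
\[
(\log\rho)''\,(dt_\theta)^2-(\log\rho)'\,\frac{|dy|^2}{2\eps}\le-c\Big((dt_\theta)^2+\frac{|dy|^2}{\eps}\Big).
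\]
The Hessian of $\log(1+w_jb_{\theta,j}/\rho\circ t_\theta)$ is at most $Cc_2$ times the last bracket. So $g_{\theta,w}$ is log-concave on $\R^d$, and it is at most $a_0$. It equals $a_0$ on $\{x_d\ge|y|^2\vee1\}$, since there $\eps t_\theta\ge3x_d/4-1/2-\sqrt{x_d}/8\ge1/8$.

The $j$th bump changes $\int_{\mathcal C}h(g_{\theta,w})$ by $v\Psi(w_j)$, where
\[
\Psi(w):=\iint\big[h\big(\rho(t)+w\chi(u)\psi(t)\big)-h(\rho(t))\big]\,du\,dt.
\]
By the choice of $\psi$, we have $\Psi^{(k)}(0)\ne0$. Let $\nu_0$ and $\nu_1$ be the laws of $c_2Y/k$, where $Y\sim\mathrm{Bin}(k,1/2)$ is conditioned to be even and odd respectively. Then $\nu_0-\nu_1$ is a multiple of a $k$th finite difference. Hence $\nu_0$ and $\nu_1$ have the same moments up to order $k-1$, and $\int\Psi\,d\nu_0\ne\int\Psi\,d\nu_1$ for small $c_2$.

The $i$th prior on the cell gives the constant $a_0$ with probability $1/2$. Otherwise it gives $g_{\theta,w}$, with the $w_j$ i.i.d.\ from $\nu_i$ and independent of $\theta$.

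\medskip\noindent\textbf{Step 2: the information in one cell.} Let $\lambda\asymp1$, and let $Q_i$ be the law of the Poisson process on $\mathcal C$ whose intensity is $\lambda$ times a draw from the $i$th prior. We claim that the squared Hellinger distance between $Q_0$ and $Q_1$ is $O(\eps^p)$.

Use the process with intensity $\lambda a_0$ as the reference measure, and let $L_g$ be the likelihood ratio of the intensity $\lambda g$. The density of $Q_i$ is $(1+\bar L_i)/2$, where $\bar L_i$ is the average of $L_{g_{\theta,w}}$. It thus suffices to bound $\|\bar L_1-\bar L_0\|^2$ in $L^2$ of the reference measure. We have
\[
\langle L_g,L_{g'}\rangle=\exp\Big\{\frac\lambda{a_0}\int_{\mathcal C}(g-a_0)(g'-a_0)\Big\}.
\]
For $g=g_{\theta,w}$ and $g'=g_{\theta',w'}$, the exponent is $A+\sum_j(\xi_jw_j+\xi_j'w_j'+\gamma_jw_jw_j')$. Here $|A|\lesssim1$, $|\xi_j|+|\xi_j'|+|\gamma_j|\lesssim v$, and $\gamma_j=(\lambda/a_0)\int b_{\theta,j}b_{\theta',j}$.

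Let $\nu_s:=(1-s)\nu_0+s\nu_1$, and write
\[
\iint e^{\xi_jw+\xi_j'w'+\gamma_jww'}\,d\nu_s(w)\,d\nu_t(w')=e_j+su_j+tu_j'+stq_j.
\]
Expand the exponential in a power series. Only monomials of degree at least $k$ in $w$ contribute to $u_j$, and only those of degree at least $k$ in each of $w$ and $w'$ contribute to $q_j$. Therefore $|u_j|+|u_j'|\lesssim v^k$ and $|q_j|\lesssim|\gamma_j|^k+v^{2k}$.

Let $\Pi(s,t)$ be the product of these $J$ integrals, each of which is at most $e^{Cv}$. With $\theta,\theta'$ independent,
\begin{equation}\label{eq:chi}
\|\bar L_1-\bar L_0\|^2=\E\Big[e^A\int_0^1\!\!\int_0^1\partial_s\partial_t\Pi\,ds\,dt\Big]\lesssim\sum_j\E|\gamma_j|^k+(Jv^k)^2.
\end{equation}

In the monotone case, $\gamma_j=0$ unless $|\theta-\theta'|\le\eps$. The sum in \eqref{eq:chi} is then $O(J\eps v^k)=O(\eps^2v^{k-1})=O(\eps^p)$.

In the log-concave case, put $u=(y-y_j)/\sigma$. Then $t_{\theta'}=t_\theta+\tau+\zeta\cdot u$, where
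\[
\tau:=\frac{\theta_0-\theta_0'+(\theta_1-\theta_1')\cdot y_j}{\eps},\qquad\zeta:=\frac{\theta_1-\theta_1'}{\sqrt\eps}.
\]
The pair $(\tau,\zeta)$ has a density bounded by $C\eps^{(d+1)/2}=Cv$. Further,
\[
\gamma_j=\frac{\lambda v}{a_0}\int\chi(u)^2\,\Gamma(\tau+\zeta\cdot u)\,du,\qquad\Gamma(\tau):=\int\psi(t)\psi(t+\tau)\,dt.
\]
Because of the vanishing moments of $\psi$, the function $\Gamma$ is the $2d$th derivative of a smooth compactly supported function. Integrating by parts in the direction $\zeta$ gives
\[
|\gamma_j|\lesssim v\,(1+|\zeta|)^{-2d}\,\mathbf 1\{|\tau|\le1+|\zeta|\}.
\]
Hence $\E|\gamma_j|^k\lesssim v^{k+1}$, and the sum in \eqref{eq:chi} is $O(\eps v^k)=O(\eps^p)$.

In both cases $(Jv^k)^2\lesssim\eps^2v^{2k-2}\le\eps^p$, because $k\ge2$. This proves the claim.

\medskip\noindent\textbf{Step 3: assembling the cells.} In the monotone case fix $0<c_-<\min(a-c_0,1)$ and $\max(a+c_0,1)<c_+<B$. Index the grid cubes of side $r$ by $i\in\Z^d$. Put $g=c_+$ on the cubes with $\sum_li_l<m$ and $g=c_-$ on those with $\sum_li_l>m$. Place independent rescaled draws from the cell prior on the remaining cubes. The result is monotone, as points in two different such cubes are not comparable. Choose $m$ so that $\E\int g=1+O(r)$, and then change $c_+$ by $O(r)$ so that $\E\int g=1$.

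In the log-concave case let $D_Z:=\{|y|^2\le x_d\le Z\}$, and define $Z_0$ by $a_0|D_{Z_0}|=1$. Let $z$ range over the points of $3r\Z^{d-1}$ with $|z|\le\sqrt{Z_0}/2$. The affine maps
\[
A_z(y,x_d):=\big((y-z)/r,\ (x_d-2z\cdot y+|z|^2)/r^2\big)
\]
preserve $\{x_d\ge|y|^2\}$, and the caps $A_z^{-1}\mathcal C$ are disjoint. For independent draws $g_z$ from the cell prior, put
\[
g:=a_0\mathbf 1_{D_Z}\prod_z\frac{g_z\circ A_z}{a_0}.
\]
This is log-concave, and on $D_Z$ the factor indexed by $z$ equals one outside its cap. Choose $Z=Z_0+O(r^2)$ so that $\E\int g=1$.

In both cases there are $\asymp N$ cells of volume $\asymp1/n$. Since $\int\psi=0$, the same adjustment works for both priors. As $\int g=1+O(N/n)$, the density $g/\int g$ belongs to the class. By Step 1, $\Delta\asymp NJv/n\asymp N\eps/n$, and $\sqrt N\eps\to\infty$ since $p>2$. By Step 2, the squared Hellinger distance between the two laws of the whole process is $O(N\eps^p)=O(c_1^p)$. For small $c_1$, Lemma~\ref{lem:fuzzy} completes the proof.
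\end{proof}

\subsection{Proof of the upper bounds in Theorem~\ref{thm:mon} and Proposition~\ref{prop:onestep}}\label{sec:upmon}

For $d=1$, the histogram with $\lceil\sqrt n\rceil$ bins, truncated at $B$, has $\E\|\tilde f-f\|_2^2\lesssim n^{-1/2}$, and \eqref{eq:onestep} applies. From now on let $d\ge2$, and write $\mathbf e=(1,\dots,1)$.

\medskip\noindent\textbf{Step 1: counting steep cubes.} For a grid cube $Q=[z,z+r\mathbf e]$ put $\omega_Q:=f(z)-f(z+r\mathbf e)$. For $L\in\{1,2,4,\dots\}$ define
\begin{gather*}
Q_L^-:=[z-Lr\mathbf e,\,z],\qquad Q_L^+:=[z+r\mathbf e,\,z+(L+1)r\mathbf e],\\
\Delta_L:=f(z-Lr\mathbf e)-f(z+(L+1)r\mathbf e),\qquad\hat\Delta_L:=\frac{\P_n(Q_L^-)-\P_n(Q_L^+)}{(Lr)^d}.
\end{gather*}
If one of $Q_L^\pm$ is not contained in $[0,1]^d$, set $\Delta_L=\hat\Delta_L:=B$ instead. Let
\[
a_Q:=\min_L\,(\Delta_L\vee L^{-1}),\qquad\hat a_Q:=\min_L\,(\hat\Delta_L\vee L^{-1}).
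\]
Both are at most $B$. We claim that
\begin{equation}\label{eq:count}
\sum_Q\omega_Q\lesssim N,\qquad\sum_Qa_Q^2\lesssim N.
\end{equation}

The cubes form $O(N)$ chains in the direction $\mathbf e$, so it suffices to bound each sum by a constant along one chain. The first sum telescopes.

For the second, number the cubes of the chain by $i=1,\dots,T$. Let $u_0\ge\dots\ge u_T$ be the values of $f$ at their successive corners, and set $u_l=2B$ for $l<0$ and $u_l=-B$ for $l>T$. Give the integer $l$ the mass $u_{l-1}-u_l$, so that the total mass is $3B$. Let $L_i$ be the least $L$ with $1/L<a_i$. Then $a_i\le2B/L_i$. Also $\Delta_{L_i}\ge a_i$, so the interval $[i-L_i,i+L_i]$ has mass at least $1/L_i$.

Select disjoint intervals from this family greedily, in order of increasing length. For each $i$ there is a selected $j$ with $L_i\ge L_j\vee(|i-j|/2)$. Therefore
\[
\sum_iL_i^{-2}\lesssim\sum_{j\text{ selected}}\ \sum_i\big(L_j\vee|i-j|\big)^{-2}\lesssim\sum_{j\text{ selected}}L_j^{-1}\le3B,
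\]
which proves \eqref{eq:count}.

\medskip\noindent\textbf{Step 2: the empirical version.} Monotonicity gives $\omega_Q\le\E\hat\Delta_L\le\Delta_L$. By Rosenthal's inequality, $\xi_L:=\hat\Delta_L-\E\hat\Delta_L$ satisfies $(\E\xi_L^8)^{1/8}\lesssim L^{-d/2}\le L^{-1}$. Using the $L$ that attains $a_Q$, we obtain
\begin{equation}\label{eq:mom}
\E\hat a_Q^8\lesssim a_Q^8.
\end{equation}
Let $\hat L$ attain $\hat a_Q$. If $\hat a_Q<\omega_Q/2$, then $\hat\Delta_{\hat L}<\omega_Q/2$, and we always have $1/\hat a_Q\le\hat L$. Chebyshev's inequality now gives
\begin{equation}\label{eq:inv}
\E\frac{\omega_Q}{\hat a_Q}\lesssim1+\sum_L\omega_QL\,\min\{1,(\omega_QL)^{-2}\}\lesssim1.
\end{equation}

\medskip\noindent\textbf{Step 3: general $h$.} On $Q$, let $\tilde f$ be the histogram value of $Q_{\hat L}^+$ computed from a second sample and truncated at $B$. Put $\tilde f=0$ on $Q$ if one of $Q_{\hat L}^\pm$ leaves the unit cube; in that case $\hat a_Q=B$.

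For $x\in Q$, the value $f(x)$ lies between the averages of $f$ over $Q_L^+$ and $Q_L^-$. Given the first sample, the bias of the untruncated histogram value is thus at most $\hat a_Q+|\xi_{\hat L}|$, and its variance is $O(\hat L^{-2})=O(\hat a_Q^2)$. By the Cauchy--Schwarz inequality and \eqref{eq:mom},
\[
\E\xi_{\hat L}^2\lesssim\sum_LL^{-2}\,\P(\hat a_Q\ge1/L)^{1/2}\lesssim\sum_LL^{-2}\min\{1,(a_QL)^4\}\lesssim a_Q^2.
\]
Hence $\E\|\tilde f-f\|_2^2\lesssim r^d\sum_Qa_Q^2\lesssim r$. Together with \eqref{eq:onestep}, this proves Proposition~\ref{prop:onestep} and the case $k=\infty$.

\medskip\noindent\textbf{Step 4: polynomials.} Since $\alpha(d,k)$ decreases in $k$, it suffices to estimate $\int f^k$. Let $\eps:=N^{-1/p}$, and divide each $Q$ into $m_Q^d$ equal cubes $R$, where $m_Q:=\lceil\hat a_Q/\eps\rceil$. From a second sample, form the $U$-statistic with kernel
\[
\sum_R|R|^{1-k}\,\mathbf 1\{x_1,\dots,x_k\in R\}.
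\]
Its conditional mean is $\sum_R|R|(\avg_Rf)^k$. This differs from $\int f^k$ by $O(\sum_R|R|\,\mathrm{osc}_R^2)$, where $\mathrm{osc}_R$ is the oscillation of $f$ on $R$. Within $Q$ these oscillations are at most $\omega_Q$, and telescoping along chains shows that their sum is at most $dm_Q^{d-1}\omega_Q$. By \eqref{eq:count} and \eqref{eq:inv}, the expected absolute conditional bias is at most a constant times
\[
r^d\sum_Q\E\frac{\omega_Q^2}{m_Q}\lesssim r^d\eps\sum_Q\omega_Q\lesssim\frac{N\eps}n.
\]
By \eqref{eq:hoeffding} and $n|R|\le1$, the conditional variance is at most a constant times
\[
\sum_R\sum_{l=1}^kn^{-l}|R|^{2-l}\lesssim n^{-2}\sum_Qm_Q^{p-2}\lesssim\frac1n+\frac{\eps^{2-p}}{n^2}\sum_Q\hat a_Q^2.
\]
Here we used $p-2=d(k-1)\ge2$ and $\hat a_Q\le B$. By \eqref{eq:count} and \eqref{eq:mom}, the expectation of the right side is $O(n^{-1}+(N\eps/n)^2)$. Since $N\eps/n\asymp n^{-\alpha(d,k)}$, the proof is complete. \qed

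\subsection{Proof of the upper bound in Theorem~\ref{thm:lc}}\label{sec:uplc}

Proposition~\ref{prop:onestep} covers $d\le3$ and $k=\infty$. Since $\beta(d,k)$ decreases in $k$, it remains to estimate $\int f^k$ for $d\ge4$ and $2\le k<\infty$.

Fix $\delta>0$, and put $W:=n^\delta$ and $\Omega:=\{|x|\le\log^2n\}$. We write $a\la b$ if $a\le C_\delta n^{C\delta}b$, with $C$ independent of $\delta$. Powers of $\log n$ are absorbed by this notation. We shall construct an estimator with risk $\la n^{-\beta(d,k)}$.

\subsubsection{Two lemmas}

The first lemma says that a log-concave density is locally close to a function of one linear coordinate.

\begin{lemma}\label{lem:ridge}
Fix $A\ge1$, and let $f\in\LC^*$ and $1/n\le s\le1$. For each $z\in s\Z^d\cap2\Omega$ there are a unit vector $u_z$, a cube $Q_z$ with center $z$, half-side $As$ and an axis parallel to $u_z$, and a function $0\le\varphi_z\lesssim1$ on $I_z:=\{u_z\cdot x:x\in Q_z\}$, such that
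\[
\sum_z\int_{Q_z}\big(f(x)-\varphi_z(u_z\cdot x)\big)^2dx\la s^2,\qquad\sum_z\TV(\varphi_z)\la s^{1-d}.
\]
\end{lemma}

\begin{proof}
Convolution with a sufficiently narrow Gaussian changes $f$ by at most $1/n$ in $L^2$, and preserves the bounds in (F3) up to constants. We may therefore assume that $f=e^{-V}$ with $V$ smooth and convex. The set $U:=\{f\ge1/n\}$ has diameter $O(\log n)$, and $V$ oscillates by at most $\ell:=C\log n$ on it.

For $x\in U$ with $\nabla V(x)\ne0$, let $\nu(x):=\nabla V(x)/|\nabla V(x)|$. Let $\varrho(x)$ be the largest radius of a ball that contains $x$ and is contained in $\{V\le V(x)\}$. This ball has center $x-\varrho(x)\nu(x)$.

Shrinking the ball in (F3) towards a mode of $f$ shows that $\{f\ge b\sup f\}$ contains a ball of radius $c(1-b)$, for $0<b<1$. The coarea formula and (F4) give $\int_U|\nabla f|\la1$ and, for $t\ge1/n$,
\[
\int_U|\nabla f|\,\mathbf 1\{\varrho<t\}\la\int_0^1\min\Big\{1,\frac t{1-b}\Big\}\,db\la t.
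\]
Summing over dyadic $t$, we see that $G:=\mathbf 1_U|\nabla f|/(\varrho\vee s)$ satisfies $\int G\la1$.

Let $B_z$ be the closed ball with center $z$ and radius $\sqrt dAs$. Let $y$ maximize $|\nabla V|$ over $U\cap B_z$, and put $u_z:=\nu(y)$. If that set is empty or the maximum is zero, any direction will do. Take $x\in U\cap B_z$ with $\nabla V(x)\ne0$, and put $e:=|\nu(x)-u_z|$ and $\varrho=\varrho(x)$. At the point $x-\varrho\nu(x)+\varrho u_z$, the value of $V$ is at most $V(x)$. The gradient inequalities at $y$ and at $x$ therefore give
\[
u_z\cdot(x-y)+\frac{\varrho e^2}2\le\frac\ell{|\nabla V(y)|}\le\frac\ell{|\nabla V(x)|},\qquad\nu(x)\cdot(y-x)\le\frac\ell{|\nabla V(x)|}.
\]
Adding them yields $\varrho e^2\lesssim se+\ell/|\nabla V(x)|$. As $e\le2$, it follows that
\[
e\lesssim\frac s{\varrho\vee s}+\Big(\frac\ell{(\varrho\vee s)|\nabla V(x)|}\Big)^{1/2}.
\]
Let $\bar f:=f\vee n^{-1}$. Since $|\nabla f|=f|\nabla V|\lesssim|\nabla V|$, the component of $\nabla\bar f$ orthogonal to $u_z$ is $O(sG+\sqrt{\ell G})$ almost everywhere on $B_z$.

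Consider a segment $[x,x']\subset Q_z$ orthogonal to $u_z$, and let $\bar G$ be the average of $G$ on it. For almost every such segment,
\[
|\bar f(x)-\bar f(x')|^2\lesssim\min\big\{1,\ s^2\bar G+s(\ell\bar G)^{1/2}\big\}^2\lesssim\ell s^2\bar G.
\]
Define $\varphi_z(t)$ as the average of $\bar f$ over $Q_z\cap\{u_z\cdot x=t\}$. Averaging the last display over such pairs $x,x'$ gives $\int_{Q_z}(\bar f-\varphi_z(u_z\cdot x))^2\lesssim\ell s^2\int_{B_z}G$. Also $\TV(\varphi_z)\lesssim s^{1-d}\int_{B_z}|\nabla\bar f|$. The balls $B_z$ have bounded overlap and $|\bar f-f|\le1/n$, so summing over $z$ finishes the proof.
\end{proof}

At the finest scale, the direction $u_z$ cannot be estimated accurately enough. The second lemma provides one kernel that serves all directions. Its squared norm is of order $M^{d+k-2}$, whereas resolving all frequencies up to $M$ would cost $M^{d(k-1)}$. By the spectrum of a function we mean the support of its Fourier transform.

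\begin{lemma}\label{lem:kernel}
For each $M\ge1$ there is a function $\kappa$ on $(\R^d)^{k-1}$ with $\|\kappa\|_2^2\lesssim W^{d(k-1)}M^{d+k-2}$ such that
\[
\Lambda_M(F):=\int\kappa(x_1-x_k,\dots,x_{k-1}-x_k)\prod_{i=1}^kF(x_i)\,dx_i
\]
has the following property. Let $F,G\in L^2$ be real with $|F|+|G|\lesssim1$, and let $F$ have compact support. Suppose that the spectrum of $G$ lies in $\{|\xi|\le MW,\ \dist(\xi,\R u)\le W\}$ for some unit vector $u$. Then
\[
\Big|\Lambda_M(F)-\int F^k\Big|\lesssim\log(2M)\,\|F-G\|_2^2.
\]
\end{lemma}

\begin{proof}
By dilation we may take $W=1$. Let $\phi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $j\in\Z$, let $F_j$ be obtained from $F$ by the Fourier multiplier $\phi(2^{-j}\xi)$, and use the same notation for other functions. Put $J:=\lceil\log_2(kM)\rceil$.

For $1\le j\le J$, take a maximal set of lines $e$ through the origin with mutual angles at least $2^{-j}$. A smooth even angular partition of unity gives $F_j-F_{j-1}=\sum_eD_{j,e}F$, where the multiplier of $D_{j,e}$ is supported in
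\[
\{2^{j-1}\le|\xi|\le2^{j+1},\ \dist(\xi,e)\le4\}.
\]
Let $S_e$ have the multiplier $\phi(\xi^\perp/K)$, where $\xi^\perp$ is the component of $\xi$ orthogonal to $e$ and the constant $K\ge4$ is fixed below. After a linear change of variables, each of these multipliers is a uniformly smooth bump in the variables on which it depends. All the operators are therefore uniformly bounded on $L^2$ and on $L^\infty$.

With $\pi(a,b):=\sum_{i=0}^{k-1}a^ib^{k-1-i}$, define
\[
\Lambda_M(F):=\int F_0^k+\sum_{j=1}^J\sum_e\int D_{j,e}F\cdot\pi(S_eF_j,S_eF_{j-1}).
\]
The $j$th term is a $k$-linear form with a bounded multiplier on $\{\xi_1+\dots+\xi_k=0\}$. On the support of this multiplier, $\xi_1$ ranges over a set of volume $O(2^{jd})$. Given $\xi_1$, only $O(1)$ lines contribute, so each of $\xi_2,\dots,\xi_{k-1}$ ranges over a set of volume $O(2^j)$. Plancherel's theorem gives the stated representation and the bound on $\|\kappa\|_2$.

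Write $E:=F-G$. We have $G_J=G$, and the spectrum of $G^{k-1}$ lies in $\{|\xi|\le2^J\}$. Hence both $\int F^k$ and $\int F_J^k$ equal $\int G^k+k\int G^{k-1}E+O(\|E\|_2^2)$. Since $F_j^k-F_{j-1}^k=(F_j-F_{j-1})\pi(F_j,F_{j-1})$, it remains to show for each $j$ that
\begin{equation}\label{eq:level}
\Big|\sum_e\int D_{j,e}F\cdot(\Pi-\Pi_e)\Big|\lesssim\|E\|_2^2,
\end{equation}
where $\Pi:=\pi(F_j,F_{j-1})$ and $\Pi_e:=\pi(S_eF_j,S_eF_{j-1})$.

Let $T:=\{\dist(\xi,\R u)\le k\}$. A product of at most $k$ filtered copies of $G$ has spectrum in $T$. Call $e$ \emph{near} if the support of the multiplier of $D_{j,e}$ meets $T$. A near line makes an angle $O(2^{-j})$ with $\R u$. We can thus fix $K=K(d,k)$ so that, for near $e$, the multiplier of $S_e$ equals one on $T\cap\{|\xi|\le k2^{j+1}\}$.

Fix an integer $j_0$ with $2^{j_0}>4k$. Call $e$ \emph{far} if its closed $2K$-neighborhood misses $T\cap\{|\xi|\ge2^{j-j_0}\}$. Far lines are not near, and all but $O(1)$ lines are far.

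\emph{Near lines.} Here $S_eG_i=G_i$ for $i\in\{j,j-1\}$. So $\|\Pi-\Pi_e\|_2\lesssim\|E\|_2$, and the part $D_{j,e}E$ of $D_{j,e}F$ contributes $O(\|E\|_2^2)$. For the bounded part $D_{j,e}G$, expand
\[
\Pi-\Pi_e=\sum_{i\in\{j,j-1\}}\Big[\partial_i\pi(G_j,G_{j-1})\,(E_i-S_eE_i)+O\big(E_i^2+(S_eE_i)^2\big)\Big],
\]
where $\partial_i$ differentiates in the argument occupied by $G_i$. The function $D_{j,e}G\cdot\partial_i\pi(G_j,G_{j-1})$ is left unchanged by $S_e$, so it is orthogonal to $E_i-S_eE_i$. The contribution is again $O(\|E\|_2^2)$.

\emph{Other lines, the term $\Pi$.} For these lines $D_{j,e}F=D_{j,e}E$, and this function is orthogonal to every function with spectrum in $T$. We may therefore replace $\Pi$ by $\Pi-\pi(G_j,G_{j-1})$, which has norm $O(\|E\|_2)$. The sum of the $D_{j,e}E$ over these lines also has norm $O(\|E\|_2)$.

\emph{Other lines, the term $\Pi_e$.} For the $O(1)$ lines that are neither near nor far, subtract $\pi(S_eG_j,S_eG_{j-1})$ from $\Pi_e$ and argue in the same way.

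For a far line, subtract $\pi(S_eF_{j-j_0},S_eF_{j-j_0})$ instead. Its spectrum lies in $\{|\xi|<2^{j-1}\}$, so it is orthogonal to $D_{j,e}E$. As $S_e(G_i-G_{j-j_0})=0$ for $i\in\{j,j-1\}$, we get
\[
\Big|\int D_{j,e}E\cdot\Pi_e\Big|\lesssim\|D_{j,e}E\|_2\sum_{i\in\{j,j-1\}}\|S_e(E_i-E_{j-j_0})\|_2.
\]
The $2K$-neighborhoods of the lines have bounded overlap in $\{|\xi|\ge2^{j-j_0}\}$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the sum over far lines is $O(\|E\|_2^2)$. This proves \eqref{eq:level}.
\end{proof}

\subsubsection{Construction and analysis of the estimator}

We use four independent samples. With $r,N,p$ as in \eqref{eq:scales}, put
\[
\eps:=N^{-1/p},\qquad\eta:=\sqrt\eps,\qquad s:=r\eta.
\]
Then
\begin{equation}\label{eq:alg}
N/n=r^2,\qquad s^2=N\eps/n=n^{-\beta(d,k)},\qquad\eta^{-(dk+k-2)}=\eps^{2-p}=N\eps^2.
\end{equation}
The final estimate of $\int f^k$ is truncated to $[0,B^{k-1}]$, so events of probability $O(1/n)$ can be ignored.

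\medskip\noindent\textbf{Step 1: standardization and a pilot.} Standardize the data by the mean and covariance $\hat\Sigma$ of the first sample. By affine equivariance, (F3) and Chebyshev's inequality, the standardized density $f^*$ belongs to $\LC^*$ with probability $1-O(1/n)$. We have $\int f^k=(\det\hat\Sigma)^{(1-k)/2}\int(f^*)^k$, and on this event $(\det\hat\Sigma)^{-1/2}=\sup f/\sup f^*\lesssim1$. We may thus assume that $f\in\LC^*$.

Let $g\in\LC^*$ minimize, to within $1/n$, the Hellinger distance to the NPMLE of the second sample. By (F1), (F3) and the triangle inequality,
\[
D:=r^2+\|f-g\|_2^2\qquad\text{satisfies}\qquad\E D\la r^2.
\]
We now condition on $g$.

\medskip\noindent\textbf{Step 2: the cells.} Apply Lemma~\ref{lem:ridge} to $g$ at scale $r$, with $A=8\sqrt d$, and keep the points $z\in\Omega$. Fix such a $z$. For $|t-u_z\cdot z|\le\sqrt dr$, let
\[
w(t):=r^2\vee\max\big\{w\in[0,r]:\ w\,\TV(\varphi_z;(t-w,t+w))\le r^2\big\}.
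\]
This function is $1$-Lipschitz. Choose a maximal family of such points $t_i$ with $|t_i-t_l|\ge\min\{w(t_i),w(t_l)\}/100$ for $i\ne l$. Let $J_i$ be the interval with center $t_i$ and half-length $w(t_i)/50$. The intervals $\frac12J_i$ cover the range of $t$. On $6J_i$ the function $w$ is within a factor two of $w(t_i)$, so the intervals $6J_i$ have bounded overlap.

The \emph{cell} $S$ attached to $(z,i)$ is the box aligned with $Q_z$ on which $u_z\cdot x\in J_i$ and the other coordinates of $x-z$ lie in $[-\sqrt dr,\sqrt dr]$. Write $J_S:=J_i$, $w_S:=w(t_i)$ and $c_S:=\varphi_z(t_i)$. Then $6S\subset Q_z$, the boxes $6S$ have bounded overlap, and $n|S|\asymp w_S/r^2\ge1$. Moreover, $\varphi_z$ oscillates by $O(r^2/w_S)$ on $6J_S$.

Suppose that $w_S\in[w,2w)$ with $2w\le r$. Then $\varphi_z$ has variation at least $r^2/(2w)$ on $(t_i-2w,t_i+2w)$. For fixed $z$ and $w$, these intervals have bounded overlap. For each $z$, only $O(1)$ cells have $w_S=r$. Summing over dyadic $w$ and over $z$, we get
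\begin{equation}\label{eq:cells}
\sum_S\frac{r^2}{w_S}\la\sum_z\big(r+\TV(\varphi_z)\big)\la N,\qquad\text{and hence}\qquad\#\{S\}\la r^{-d}.
\end{equation}

Let $e_z(t)$ be the average of $(f-\varphi_z(t))^2$ over the section $Q_z\cap\{u_z\cdot x=t\}$. Define
\[
E_S:=(r^2/w_S)^2+\sup\{\avg_Ie_z:\ I\text{ an interval},\ 6J_S\subset I\subset I_z\}.
\]
Then $\avg_{6S}(f-c_S)^2\lesssim E_S$. On $J_S$, the supremum is bounded by the Hardy--Littlewood maximal function of $e_z$. As $e_z$ is bounded, the weak type inequality shows that this maximal function has integral $O(r/n+\log n\int e_z)$ over $I_z$. Also $|S|(r^2/w_S)^2\asymp n^{-1}r^2/w_S$. Lemma~\ref{lem:ridge} and \eqref{eq:cells} therefore give
\begin{equation}\label{eq:ES}
\sum_S|S|E_S\la D.
\end{equation}

\medskip\noindent\textbf{Step 3: classifying the cells.} Tile $6S$ by $6^d$ translates $R$ of $S$. Using the third sample, call $S$ \emph{regular} if $n|S|c_S\ge\log^2n$ and $\P_n(R)/|R|\in[c_S/2,2c_S]$ for all these $R$. Otherwise call $S$ \emph{singular}. By Chernoff's bound, outside an event of probability $O(1/n)$, all cells with $n|S|c_S\ge\log^2n$ satisfy the following:
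\begin{itemize}
\item if $S$ is regular, then $\avg_Rf\in[c_S/4,4c_S]$ for every $R$;
\item if $S$ is singular, then $\avg_Rf\notin[3c_S/4,3c_S/2]$ for some $R$.
\end{itemize}
We condition on a third sample for which this holds. The \emph{coordinates of a box} are those in which it becomes $[-1,1]^d$. We claim:
\begin{itemize}
\item[(a)] If $S$ is regular, then $f$ has Lipschitz constant $O(E_S^{1/2})$ on $2S$, in the coordinates of $S$.
\item[(b)] If $S$ is singular, then $\sup_{2S}f^2\la E_S$.
\end{itemize}

To prove (a), let $x\in4S$. There is a half-space with $x$ on its boundary on which $f\le f(x)$ almost everywhere. It contains a corner tile $R$, so $f(x)\ge c_S/4$. By log-concavity, $f\ge(f(x)c_S/4)^{1/2}$ at all midpoints between $x$ and a point of $4S$. Since $\avg_{4S}f\le4c_S$, this gives $f(x)\lesssim c_S$.

Thus the concave function $\log(f/c_S)$ is $O(|f/c_S-1|)$ on $4S$. The Lipschitz constant of a concave function on $[-2,2]^d$ is at most a constant times its $L^1$ norm on $[-4,4]^d$ \citep[Section 6.3]{EG92}. This proves (a).

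To prove (b), note first that $c_S^2\la E_S$. Indeed, either $c_S\le\log^2n/(n|S|)\la r^2/w_S$, or $c_S^2\lesssim\avg_{6S}(f-c_S)^2$.

Now fix $x\in2S$ with $\lambda:=f(x)>0$, and put $t_0:=u_z\cdot x$. Let $m(t)$ be the average of $f$ over the section of $Q_z$ at height $t$. This function is upper semicontinuous, and it is log-concave by Pr\'ekopa's theorem. Shrinking the ball in (F3) towards $x$ gives a ball in $Q_z$, of radius $\gtrsim r/\log^2n$, on which $f\gtrsim\lambda$. Hence there is $\gamma\le4^{-d}$ with $1/\gamma\la1$ such that the closed interval $T:=\{m\ge\gamma\lambda\}$ satisfies $r\la|T|$.

If $T$ meets $3J_S$, then $w_S\la|T\cap6J_S|$. As $m\le\varphi_z+e_z^{1/2}$, we obtain $\lambda^2\la\avg_{6J_S}m^2\lesssim c_S^2+E_S$.

Otherwise let $t_1$ be the point of $T$ closest to $t_0$, so that $|t_1-t_0|\gtrsim w_S$. For $b\in[1/2,3/4]$, the section at height $t=(1-b)t_0+bt_1$ contains the image of the section at height $t_1$ under $x'\mapsto(1-b)x+bx'$. By log-concavity and Jensen's inequality, the average of $f^2$ over the section at height $t$ is at least
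\[
b^{d-1}\lambda^{2-2b}m(t_1)^{2b}\ge2^{1-d}\gamma^{3/2}\lambda^2\ge2\gamma^2\lambda^2.
\]
On the other hand, $m(t)<\gamma\lambda$. Since $e_z(t)$ is at least the variance of $f$ on the section, $e_z(t)\ge\gamma^2\lambda^2$. These heights $t$ fill a fixed fraction of the smallest interval that contains them and $6J_S$. So $\lambda^2\la E_S$ in this case too, and (b) follows.

\medskip\noindent\textbf{Step 4: the estimator.} Take a smooth $\chi\ge0$ supported in $(-1,1)^d$ with $\sum_{j\in\Z^d}\chi(\cdot-j)^k=1$. For each $z$, take smooth functions $\zeta_i\ge0$ supported in $J_i$, such that $\sum_i\zeta_i^k=1$ on the range of $t$ and $|\zeta_i^{(l)}|\le C_lw(t_i)^{-l}$ for all $l$. They exist because overlapping intervals $J_i$ have comparable lengths and the $\frac12J_i$ cover.

Let $x_S$ denote the point $x$ in the coordinates of $S$. Consider all nonzero products
\[
\chi_q(x):=\chi\Big(\frac{x-z}r\Big)\,\zeta_i(u_z\cdot x)\,\chi\Big(\frac{x_S}\eta-j\Big),\qquad j\in\Z^d.
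\]
Here $q$ is the translate of $\eta S$ that supports the last factor, and we say that $q$ belongs to $S$. Each cell has $O(\eta^{-d})$ such boxes, and they satisfy $2q\subset2S$. The boxes $2q$ have bounded overlap. In the coordinates of $q$, the derivatives of $\chi_q$ of each order are uniformly bounded. Finally, $\sum_q\chi_q^k\le1$, with equality on $\frac12\Omega$.

Let $F_q$ be the function $\chi_qf$ written in the coordinates of $q$, and let $v_q:=2^{-d}|q|$. By (F3),
\[
\int f^k=\sum_qv_q\int F_q^k+O(1/n).
\]
Put $M_q:=1$ if $q$ belongs to a regular cell, and $M_q:=1/\eta$ otherwise. By Lemma~\ref{lem:kernel}, the quantity $\sum_qv_q\Lambda_{M_q}(F_q)$ has the form $\int K\,dP^k$ for a known kernel $K=\sum_qK_q$, with $K_q$ supported in $q^k$. Our estimator is the $U$-statistic with kernel $K$, computed from the fourth sample.

\medskip\noindent\textbf{Step 5: the bias.} By Lemma~\ref{lem:kernel}, the bias is $\la n^{-1}+\sum_qv_q\|F_q-G_q\|_2^2$ for any functions $G_q$ that are admissible in that lemma. We work in the coordinates of $q$. Let $V$ be the operator with multiplier $\phi(2\xi/(M_qW))$. Since $\chi_q$ is uniformly smooth and $W=n^\delta$, the squared $L^2$ norm of its Fourier transform on $\{|\xi|\ge W/2\}$ is $\la1/n$.

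If $q$ belongs to a regular cell, take $G_q:=(\avg_qf)\,V\chi_q$. By (a), $\|F_q-G_q\|_2^2\la\eta^2E_S+1/n$.

Now let $q$ belong to a singular cell. Apply Lemma~\ref{lem:ridge} to the true density $f$ at scale $s$. The box $q$ has diameter $O(s)$, so for $A$ large it lies in one of the resulting cubes. This provides bounded functions $\varphi_q$, each depending on one linear coordinate only, such that
\[
\sum_q\int_q(f-\varphi_q)^2\la s^2.
\]
Here we used the bounded overlap of the boxes $q$.

In the coordinates of $q$, the function $\varphi_q$ depends only on $u\cdot x$ for some unit vector $u$. Let $S_u$ have the multiplier $\phi(2\xi^\perp/W)$, where $\xi^\perp$ is the component orthogonal to $u$. Take $G_q:=VS_u(\chi_q\varphi_q)$, which is admissible. Since $S_u(\chi_q\varphi_q)=\varphi_qS_u\chi_q$,
\[
\|F_q-G_q\|_2^2\la\|F_q-VF_q\|_2^2+v_q^{-1}\int_q(f-\varphi_q)^2+1/n.
\]
Let $\lambda_S:=\sup_{2S}f$. The multiplier of $V$ equals one for $|\xi|\le1/(2\eta)$, so Plancherel's theorem gives
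\[
\|F_q-VF_q\|_2^2\lesssim\sup_{|y|\le\eta}\|F_q(\cdot+y)-F_q\|_2^2\lesssim\eta^2\lambda_S^2+\eta\lambda_S\TV(f;2q).
\]
The superlevel sets of $f$ are convex. By the coarea formula, the variation of $f$ inside $2S$ is therefore $O(\lambda_S)$ in the coordinates of $S$. Hence the variations $\TV(f;2q)$, each taken in the coordinates of $q$, sum to $O(\eta^{1-d}\lambda_S)$ over the boxes of $S$. As $v_q\asymp\eta^d|S|$, we deduce from (b) that
\[
\sum_{q\text{ of }S}v_q\|F_q-VF_q\|_2^2\lesssim\eta^2|S|\lambda_S^2\la\eta^2|S|E_S.
\]
Summing over all cells and using \eqref{eq:ES}, we find that the bias is $\la s^2+\eta^2D$. The expectation of this bound is $\la s^2$.

\medskip\noindent\textbf{Step 6: the variance.} We use \eqref{eq:hoeffding}. Since the boxes have bounded overlap, it suffices to add the contributions of the individual $K_q$. Rescaling and the Cauchy--Schwarz inequality bound the contribution of $K_q$ for $|I|=l$ by $Cn^{-l}v_q^{2-l}\|\kappa\|_2^2(\sup_qf)^{2k-l}$. As $2k-l\ge2$, the boxes of a cell $S$ contribute
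\[
\la\frac{|S|}n\,(n|S|)^{1-l}\,\eta^{-d(l-1)}\,M_q^{d+k-2}\,\lambda_S^2.
\]
For singular cells, $n|S|\gtrsim1$, (b), \eqref{eq:ES} and \eqref{eq:alg} bound the total by
\[
\la\eta^{-(dk+k-2)}D/n=N\eps^2D/n,
\]
whose expectation is $\la s^4$.

For regular cells $M_q=1$. By \eqref{eq:cells}, the totals for $l=1$, $l=2$ and $l\ge3$ are respectively
\[
\la\frac1n,\qquad\la\frac{(r\eta)^{-d}}{n^2}=\frac{s^{-d}}{n^2},\qquad\la\frac{\eta^{-d(k-1)}N}{n^2}\le\frac{N^2\eps^2}{n^2}.
\]
For $d\ge4$ we have $\beta(d,k)\le3/(d+2)\le4/(d+4)\le1/2$. Each of the three bounds is therefore at most $s^4$.

The risk is thus $\la s^2=n^{-\beta(d,k)}$. Since $\delta>0$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}

\subsubsection{The upper bound}

By affine equivariance we may assume that $f\in\LC^*$. Among the densities proportional to $\hat f_n^{\,t}$, the likelihood is largest at $t=1$. Differentiating in $t$ gives $Z:=\P_n[\log\hat f_n]=-H(\hat f_n)$.

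By the definition of the NPMLE, $Z+H(f)\ge(\P_n-P)[\log f]$. The right side is $O(n^{-1/2})$ in $L^1$, by (F3).

For the other direction, let $g:=\hat f_n\vee n^{-2}$, and let $D_n$ be the supremum in (F2). By (F5), the oscillation of $\log g$ is at most $L:=(Z+d+2\log n)_+$. Its superlevel sets are convex, so $Z\le P[\log g]+D_nL$. Use $\log u\le u-1$ on $\Omega=\{|x|\le\log^2n\}$ and (F3) outside $\Omega$. This gives $P[\log(g/f)]\le C(1+L)/n$. Hence
\[
Z+H(f)\le(D_n+C/n)(1+L).
\]
On $\{D_n\le1/4\}$ this forces $L\lesssim\log n$. Since $\P(D_n>1/4)\le4\E D_n$, the bound follows from (F2). \qed

\subsubsection{The lower bound}

Let $r=n^{-1/(d+1)}$ and $N=r^{1-d}$. Put $t(x):=(x_d-|y|^2)/r^2$ and $\rho(t):=1-e^{-t}$. Let $\chi$ and $\psi$ be nonnegative smooth functions supported in the unit balls of $\R^{d-1}$ and $\R$, each equal to one near the origin. With $D_Z$ and the points $z$ as in Step 3 of the proof of Proposition~\ref{prop:lower}, for $a_0=1$, define on $D_Z$
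\[
g:=\rho(t)+\sum_zw_zb_z,\qquad b_z:=c\,\chi\Big(\frac{y-z}r\Big)\psi(t),\qquad w_z\in[0,1].
\]
The Hessian of $\rho(t)$ is $-e^{-t}((dt)^2+2|dy|^2/r^2)$. For small $c$ it dominates the Hessians of the bumps. So $g$ is nonnegative and concave on $D_Z$, and hence log-concave. The cells are the supports of the $b_z$ in $D_Z$.

Let $m:=\lceil\log n\rceil$ and $Y:=\mathrm{Bin}(2m,1/2)-m$. Let $\nu_0$ and $\nu_1$ be the laws of $(Y/m)^2$ given that $Y$ is even and odd respectively. Then $\nu:=\nu_0-\nu_1$ annihilates all polynomials of degree less than $m$, and $\nu(\{0\})\gtrsim m^{-1/2}$. Under the $i$th prior the $w_z$ are i.i.d.\ from $\nu_i$. Choose $Z$ so that $\E\int g=1$.

On one cell, take the Poisson process with $w_z=1$ as the reference. The likelihood ratios have inner products $\exp\{\gamma(1-w)(1-w')\}$, where $\gamma:=2n\int b_z^2/(\rho(t)+b_z)\lesssim1$. The squared $L^2$ distance between the two mixtures is thus
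\[
\sum_{l\ge0}\frac{\gamma^l}{l!}\Big(\int(1-w)^l\,d\nu\Big)^2\le4\sum_{l\ge m}\frac{\gamma^l}{l!}.
\]
This is smaller than any power of $1/n$. Summing the total variation distances over the cells verifies condition (ii) of Lemma~\ref{lem:fuzzy}.

It remains to separate the entropies. The rational function $G(u):=\int(u+w)^{-1}d\nu(w)$ has $m+1$ simple poles and is $O(u^{-m-1})$ at infinity. Hence
\[
G(u)=\frac{\nu(\{0\})}u\prod_{j=1}^m\Big(1+\frac{m^2u}{j^2}\Big)^{-1}.
\]
Integrating twice, we find for $a>0$ that
\[
\Phi(a):=\int(a+w)\log(a+w)\,d\nu(w)=\int_a^\infty(u-a)G(u)\,du\ge0.
\]
Restricting to $u\in[2m^{-2},3m^{-2}]$ shows that $\Phi(a)\gtrsim m^{-5/2}$ for $a\le m^{-2}$.

One cell contributes $\int b_z\,\Phi(\rho(t)/b_z)$ to the difference between the prior means of $\int g\log g$. The part of the cell where $b_z=c$ and $\rho(t)\le cm^{-2}$ has volume $\gtrsim m^{-2}/n$. Therefore $\Delta\gtrsim m^{-9/2}N/n$. Since $N/n=n^{-2/(d+1)}$, Lemma~\ref{lem:fuzzy} with $h(u)=-u\log u$ gives the result. \qed

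\end{document}
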